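# Lévy Castles: a continuum of renormalisation fixed points for random interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivated by the Brownian Castle of Cannizzaro and Hairer, we ask which scaling exponents a local Markovian interface in $1+1$ dimensions can have. We show that every pair $(\alpha,z)$ with $2\le z<\min(1+2\alpha,\,3+\alpha)$ occurs. For each pair we construct a scale-invariant reversible Markov process with discontinuous profiles. We prove that it is the scaling limit, in equilibrium, of a whole class of nearest-neighbour models with bounded rates. Any two of these fixed points are joined by crossover processes in both directions, and the renormalisation flow has periodic orbits. The main step is a uniqueness theorem for the Dirichlet form of a dense system of coalescing and fragmenting Brownian walls.

**Contents.** 1 Introduction. 2 Preliminaries. 3 The Dirichlet form of the Lévy Castle. 4 The discrete interfaces and convergence. A Some proofs.

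## 1 Introduction

A renormalisation fixed point for $(1+1)$-dimensional interfaces is a randomly evolving height function which is Markovian, local, and looks the same at all scales: $\lambda^{-\alpha}h(\lambda^zt,\lambda x)$ has the same law as $h$. The Edwards–Wilkinson equation has $(\alpha,z)=(\frac12,2)$, and the KPZ fixed point [MQR] has $(\frac12,\frac32)$. Cannizzaro and Hairer discovered a third one, the Brownian Castle [CH2], with exponents $(1,2)$. It is built from a Brownian motion indexed by the Brownian Web [TW, FINR], which is why they realised the Web as a random $\mathbb R$-tree in [CH1]. Its profiles have a dense set of jumps, or *walls*, which move as coalescing Brownian motions.

This discovery raises two questions. How many fixed points are there, and how are they connected by the renormalisation flow? We show that there is a two-parameter continuum of them, with all possible connections. We keep the picture of Brownian walls, but allow a wall to split and let its diffusivity depend on its size. There is then no tree of characteristics along which the dynamic can be solved, so a different construction is needed.

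Here are the microscopic models. Let $f$ and $c$ be positive, continuous, even functions on $\mathbb R$, with $\int f=1$ and $c$ bounded. The state is a function $h:\mathbb Z\to\mathbb R$. At rate $c(h(x+1)-h(x-1))$, the height $h(x)$ is replaced by a sample from the density proportional to
$$y\mapsto f(y-h(x-1))\,f(h(x+1)-y).\tag{1.1}$$
Initially, $h(0)=0$ and the increments are i.i.d. with density $f$. We call this the *$(f,c)$-model*. It is the heat-bath dynamic of the gradient interface with potential $-\log f$, run at a speed which depends on the local slope.

We call a random field $\mathfrak h$ on $\mathbb R_+\times\mathbb R$ with $\mathfrak h(0,0)=0$ a *reversible Markov interface* if the following holds for every $M>0$. Let $U$ be independent of $\mathfrak h$ and uniform on $[0,M)$. Then the profile $\mathfrak h(t,\cdot)+U$, viewed up to additive constants in $M\mathbb Z$, is a stationary, reversible and mixing Markov process whose law is invariant under spatial translations. The only purpose of $M$ is to make the invariant measure finite. Set
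$$\mathcal T=\{(\alpha,z):\ 2\le z<\min(1+2\alpha,\,3+\alpha)\}.$$

**Theorem 1.1.** *Let $(\alpha,z)\in\mathcal T$, $a=1/\alpha$ and $\gamma=(z-2)/\alpha$. There exists a reversible Markov interface $\mathfrak h_{\alpha,z}$ with the following properties.*

1. *If $f(r)\sim|r|^{-1-a}$ and $c(r)\sim|r|^{-\gamma}$ as $|r|\to\infty$, then the $(f,c)$-model satisfies*
$$n^{-\alpha}h(n^zt,\lfloor nx\rfloor)\longrightarrow\mathfrak h_{\alpha,z}(t,x)\qquad\text{as }n\to\infty.$$
2. *For every $\lambda>0$, the field $\lambda^{-\alpha}\mathfrak h_{\alpha,z}(\lambda^zt,\lambda x)$ has the law of $\mathfrak h_{\alpha,z}$.*
3. *For every $t$, $\mathfrak h_{\alpha,z}(t,\cdot)-\mathfrak h_{\alpha,z}(t,0)$ is a symmetric $a$-stable Lévy process.*

Here and below, fields converge in the sense of space-time finite-dimensional distributions. Multiplicative constants in the tails of $f$ and $c$ can be absorbed in the units of height and time.

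*Proof.* The pair $\pi(r)=|r|^{-1-a}$, $D(r)=|r|^{-\gamma}$ is regular in the sense of Definition 2.1. The rescaled model is a lattice approximation of it in the sense of Definition 4.1, with $f_n=n^\alpha f(n^\alpha\cdot)$, $c_n=n^{\alpha\gamma}c(n^\alpha\cdot)$ and $\varepsilon_n=n^{-\alpha}$. The result therefore follows from Theorem 4.6 and Proposition 4.7. ∎

Since the limit is mixing, $\mathfrak h_{\alpha,z}(1,0)$ is not deterministic. Hence $h(t,0)$ fluctuates exactly on the scale $t^{\alpha/z}$. Our second result describes the flow between these fixed points.

**Theorem 1.2.**

1. *Let $(\alpha_0,z_0),(\alpha_1,z_1)\in\mathcal T$. There is a reversible Markov interface $\mathfrak h$ such that $\lambda^{-\alpha_0}\mathfrak h(\lambda^{z_0}t,\lambda x)\to\mathfrak h_{\alpha_0,z_0}$ as $\lambda\to0$ and $\lambda^{-\alpha_1}\mathfrak h(\lambda^{z_1}t,\lambda x)\to\mathfrak h_{\alpha_1,z_1}$ as $\lambda\to\infty$.*
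2. *For every $(\alpha,z)\in\mathcal T$, there is a reversible Markov interface which is invariant under the corresponding scaling for $\lambda=2$, but not for all $\lambda$.*
3. *For every compact $\mathcal K\subset\mathcal T$, there is a single $(f,c)$-model which has every $\mathfrak h_{\alpha,z}$, $(\alpha,z)\in\mathcal K$, as a subsequential scaling limit.*

*The processes in 1 and 2 are limits of rescaled $(f,c)$-models.*

In particular, no continuous functional can be strictly monotone along all non-trivial renormalisation trajectories of local Markov interfaces, even reversible ones.

All these processes belong to one family, which we call *Lévy Castles*. They are indexed by a Lévy density $\pi$ and a diffusivity $D$. For a profile with walls of sizes $r_i$ at positions $x_i$, the Dirichlet form is
$$\mathcal E(F)=\tfrac12\,\mathbb E\sum_iD(r_i)\,|\partial_{x_i}F|^2 .$$
This expression would also describe independent walls, which conserve every $r_i$ separately. The interaction lies entirely in the domain: $F$ must not distinguish two walls at the same position from one wall of the combined size. This boundary condition is the analytic expression of coalescence and of its time reversal, fragmentation.

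Walls are dense, so collisions occur at all scales, and the boundary condition might conceivably fail to determine the process. Soft arguments only place the limits of the lattice models between a largest and a smallest domain. The heart of the paper is Theorem 3.4, which shows that the two coincide. It rests on a comparison between Lévy bridges with different endpoints (Proposition 2.5). No spectral gap or other relaxation estimate for the lattice models is needed.

Our results concern reversible models started in equilibrium. We do not treat deterministic initial data or the paths of individual walls. The crossover from the Brownian Castle to KPZ is not addressed.

### 1.1 Relation to previous constructions

Heat-bath dynamics with convex potentials are studied in [CLL], and a general approach to equilibrium limits of reversible interfaces is developed in [LLTZ]. The potentials in Theorem 1.1 grow logarithmically, and the limits are not Gaussian. Heavy-tailed external noise is known to change growth exponents, see [Zh] and, for last passage percolation, [HM]. Aggregation–fragmentation models, including ones with mass-dependent diffusion, have been studied non-rigorously and related to interfaces in [MKB, RDCB]. Another scale-invariant object built from the Brownian Web is the distance of [VV].

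Konarovskyi and von Renesse [KvR] used Dirichlet forms to construct a reversible system of coalescing and fragmenting Brownian particles, with a different invariant measure. The closest work in method is that of Andres and von Renesse [AvR]. They proved that a particle system converges to the Wasserstein diffusion, *assuming* a uniqueness property analogous to Theorem 3.4. Like them, we use Mosco convergence [Mo, KS]. Coarse-graining of that diffusion was studied by Sturm [St]. The idea of letting one distinguished jump absorb the constraint in a bridge goes back to size-biased sampling [PPY] and to the study of conditioned heavy-tailed sums [AL].

### 1.2 Outline of the paper

Section 2 collects what we need on Lévy profiles and proves the comparison of bridges. In Section 3 we define the Dirichlet form, identify a core and prove irreducibility. In Section 4 we prove convergence of the lattice models and deduce Theorem 1.2. Three auxiliary lemmas are proved in the appendix.

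### Notation

We write $\mathbb R^*=\mathbb R\setminus\{0\}$, $\langle S\rangle=1+|S|$ and $\chi_x=\mathbf 1_{[x,\infty)}$. We abbreviate $\pi(r)D(r)$ to $\pi D(r)$. We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. In Section 2.2 and in Proposition 3.5, the constant $C$ depends only on the constants $K,\delta$ of Definition 2.1.

## 2 Preliminaries

### 2.1 Lévy profiles in a nutshell

**Definition 2.1.** A pair $(\pi,D)$ of positive, continuous, even functions on $\mathbb R^*$ is *regular* if there are $K\ge1$ and $\delta\in(0,1)$ with the following properties. The function $\pi$ is locally Lipschitz with $|r\pi'(r)|\le K\pi(r)$, and for $0<r\le s$ and $\lambda=s/r$,
$$\begin{aligned}&\text{(R1)}\ \ D(s)\le KD(r),&&\text{(R2)}\ \ \frac{\pi(s)}{D(s)}\le K\lambda^{-\delta}\frac{\pi(r)}{D(r)},\\ &\text{(R3)}\ \ \pi(s)\le K\lambda^{-1-\delta}\pi(r),\qquad&&\text{(R4)}\ \ \pi D(s)\ge K^{-1}\lambda^{-3+\delta}\pi D(r).\end{aligned}$$

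For $\pi=|r|^{-1-a}$ and $D=|r|^{-\gamma}$, these conditions read $\gamma\ge0$, $\gamma<1+a$, $a>0$ and $a+\gamma<2$. This is the region $\mathcal T$.

In general they imply $\pi(s)\gtrsim\lambda^{-3+\delta}\pi(r)$ and $D(s)\gtrsim\lambda^{-2}D(r)$. Thus $\pi$ and $D$ change by bounded factors when their argument is doubled. Moreover, for $b>0$,
$$\int_{|r|>b}\pi\asymp b\pi(b),\qquad\int_{|r|\le b}r^2\pi\lesssim b^3\pi(b),\qquad\int_{|r|\le b}r^2\pi D\lesssim b^3\pi D(b).\tag{2.1}$$
In particular $\int(r^2\wedge1)\pi D<\infty$.

Fix a regular pair and $M>0$. Let $\mathcal X$ be the space of càdlàg functions on $\mathbb R$ modulo constants in $M\mathbb Z$. Let $\mu$ be the law on $\mathcal X$ under which $h(0)$ is uniform modulo $M$ and $h-h(0)$ is an independent two-sided symmetric pure jump Lévy process with Lévy density $\pi$.

The jumps $(x_i,r_i)$ of $h$ form a Poisson process, and $\mu$ is invariant under the addition of constants. The Mecke formula therefore gives, for $\Psi\ge0$,
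$$\mathbb E\sum_i\Psi(h,x_i,r_i)=\mathbb E\iint\Psi(h+r\chi_x,x,r)\,\pi(r)\,dr\,dx.\tag{2.2}$$
Consequently, a property holds for $\mu$-a.e. $h$ if and only if it holds for $h+r\chi_x$ for $\mu\otimes dx\otimes dr$-a.e. $(h,x,r)$. We use this freely.

For a function $\Phi$ of a point configuration $\omega$, let $\mathfrak d_v\Phi(\omega)=\Phi(\omega+\delta_v)-\Phi(\omega)$. We need a Poincaré inequality with exponent below $2$. See [Tr] for related inequalities.

**Lemma 2.2.** *There is a universal $C$ such that, for every Poisson process with $\sigma$-finite intensity $\mathfrak m$ and every bounded measurable $\Phi$,*
$$\|\Phi-\mathbb E\Phi\|_{3/2}\le C\,\Big\|\Big(\int|\mathfrak d_v\Phi|^2\,\mathfrak m(dv)\Big)^{1/2}\Big\|_{3/2}.$$

### 2.2 Comparison of bridges

In this subsection we assume $\pi(1)=1$. Let $\omega=\sum_i\delta_{x_i,r_i}$ be a Poisson process on $(0,1]\times\mathbb R^*$ with intensity $dx\,\pi(r)dr$. Set $\kappa=1/\pi$, with $\kappa(0)=0$, and
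$$R=\lim_{\varepsilon\to0}\sum_{|r_i|>\varepsilon}r_i,\qquad Q=\sum_i\kappa(r_i).$$
Almost surely $0<Q<\infty$. For $S\in\mathbb R$, define
$$\rho_S=\frac1{\kappa(S-R)+Q},\qquad p(S)=\mathbb E\rho_S,\qquad\bar\rho_S=\frac{\rho_S}{p(S)}.$$
Multiply a function $F\ge0$ by $1=\sum_i\kappa(r_i)/Q$ and apply the Mecke formula. This gives
$$\mathbb EF(\omega)=\int_{\mathbb R}\int_0^1\mathbb E\big[F(\omega+\delta_{y,S-R})\,\rho_S\big]\,dy\,dS.\tag{2.3}$$
Hence $p$ is the density of $R$, and the law of $\omega$ given $R=S$ is the *bridge*
$$\nu_S(F)=\int_0^1\mathbb E\big[F(\omega+\delta_{y,S-R})\,\bar\rho_S\big]\,dy.$$
All bridges are thus expressed through one unconditioned Poisson process, with weights which are positive and locally Lipschitz in $S$.

Let $A_b$ be the event that $|r_i|\le b$ for all $i$, and set $Z_b=1+|R/b|^3+Q/\kappa(b)$. Then
$$1/\rho_S\lesssim\kappa(b)Z_b\qquad\text{for }|S|\le2b.\tag{2.4}$$
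Let $b\ge1$, so that $b\pi(b)\lesssim1$. Given $A_b$, both $R/b$ and $Q/\kappa(b)$ are Poisson sums of bounded terms. The first is centred with variance $\lesssim b\pi(b)$, and the second has mean $2b\pi(b)$. Therefore, for every fixed $m$,
$$\mathbb P(A_b)\gtrsim1,\qquad\mathbb E[Z_b^m;A_b]\lesssim1\qquad(b\ge1).\tag{2.5}$$

**Lemma 2.3.** *The variables $Y_S=\kappa(\langle S\rangle)\rho_S$ have moments of all orders, bounded uniformly in $S$. Moreover,*
$$p(S)\asymp\pi(\langle S\rangle),\qquad|p'(S)|\lesssim\frac{p(S)}{\langle S\rangle},\qquad\bar\rho_S+\langle S\rangle|\partial_S\bar\rho_S|\lesssim Y_S+Y_S^2 .$$

*Proof.* Write $\sigma=\langle S\rangle$ and let $t\le\frac14$. If $Y_S>Ct^{-3}$ for a suitable $C$, then $A_{t\sigma}$ occurs and $|S-R|\le t\sigma$.

If $|S|\le1$, this has probability at most $\mathbb P(A_{2t})\le\exp(-t^{-\delta}/C')$, by (2.1) and (R3).

If $|S|>1$, it forces $|R|\ge\sigma/4$. By (2.1) there is $\theta>0$ such that, for all $b>0$,
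$$\mathbb E[e^{\pm\theta R/b};A_b]=\exp\Big(\int_{|r|\le b}(\cosh(\theta r/b)-1)\pi-\int_{|r|>b}\pi\Big)\le1 .$$
Taking $b=t\sigma$ bounds the probability by $2e^{-\theta/(4t)}$.

This proves the moment bounds, and hence $p(S)\lesssim\pi(\sigma)$. The reverse bound follows from (2.4) and (2.5) with $b=\sigma$.

With $u=S-R$, we have $|\partial_S\rho_S|\lesssim\rho_S^2\kappa(u)/|u|$. This is $\lesssim\rho_S/\sigma$ if $|u|\ge\sigma$. If $|u|\le\sigma$, it is $\lesssim\rho_SY_S/\sigma$ by (R3). Thus $\sigma\kappa(\sigma)|\partial_S\rho_S|\lesssim Y_S+Y_S^2$, which gives the remaining claims. ∎

The next lemma controls the effect of changing the endpoint of the bridge.

**Lemma 2.4.** *For every bounded measurable $\Phi$ and every $T\in\mathbb R$,*
$$\int\pi D(r)\,p(T-r)\,\big|\mathbb E[\Phi(\bar\rho_T-\bar\rho_{T-r})]\big|^2dr\ \lesssim\ e:=\int\pi D(r)\,\mathbb E\Big[\rho_{T-r}\int_0^1|\mathfrak d_{x,r}\Phi|^2dx\Big]dr .$$

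*Proof.* Let $\sigma=\langle T\rangle$, $m_b=\mathbb E[\Phi\mid A_b]$ and $N(b)=(e\,\kappa(b)/D(b))^{1/2}$.

*Step 1: truncated oscillation.* Let $b\ge\sigma$. For $|r|\le b$, (R1) and (2.4) give
$$1\lesssim\frac{\kappa(b)}{D(b)}\,Z_b\,D(r)\rho_{T-r}.$$
Given $A_b$, the process $\omega$ is Poisson with intensity restricted to $|r|\le b$. Apply Lemma 2.2 to it, insert the last inequality, and use Hölder's inequality with $\frac23=\frac12+\frac16$. By (2.5),
$$\|(\Phi-m_b)\mathbf 1_{A_b}\|_{3/2}\lesssim N(b)\,\|Z_b^{1/2}\mathbf 1_{A_b}\|_6\lesssim N(b).$$
Since $A_\sigma\subset A_b$ and $\mathbb P(A_\sigma)\gtrsim1$, we also have $|m_b-m_\sigma|\lesssim N(b)$. Hence
$$\|(\Phi-m_\sigma)\mathbf 1_{A_b}\|_{3/2}\lesssim N(b)\qquad(b\ge\sigma).\tag{2.6}$$

*Step 2: removing the truncation.* Let $S\in\mathbb R$, $b\ge\sigma\vee\langle S\rangle$ and $b_k=2^kb$. Set $w_S=\bar\rho_S+\langle S\rangle|\partial_S\bar\rho_S|$. By Lemma 2.3, $\|w_S\|_3\lesssim1$. Outside $A_{b_{k-1}}$ we have $Q\gtrsim\kappa(b_k)$, so there $w_S\lesssim\kappa(b)/\kappa(b_k)$.

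Split the space into $A_b$ and the sets $A_{b_k}\setminus A_{b_{k-1}}$, $k\ge1$. By (2.6) and (R2),
$$\mathbb E\big[|\Phi-m_\sigma|\,w_S\big]\lesssim\sum_{k\ge0}\frac{\kappa(b)}{\kappa(b_k)}N(b_k)=\sqrt e\,\kappa(b)\sum_{k\ge0}\Big(\frac{\pi(b_k)}{D(b_k)}\Big)^{1/2}\lesssim N(b).\tag{2.7}$$

*Step 3: integration in $r$.* Since $\mathbb E\bar\rho_S=1$ for all $S$, we may replace $\Phi$ by $\Phi-m_\sigma$ in $I(r):=|\mathbb E[\Phi(\bar\rho_T-\bar\rho_{T-r})]|^2$.

Suppose $|r|\le\sigma/2$. Write $\bar\rho_T-\bar\rho_{T-r}=\int_{T-r}^T\partial_S\bar\rho_S\,dS$, where $\sigma/2\le\langle S\rangle\le2\sigma$. Then (2.7) with $b=2\sigma$ gives $I(r)\lesssim(r/\sigma)^2N(\sigma)^2$. Also $p(T-r)\lesssim\pi(\sigma)$. By (2.1), these values of $r$ contribute at most a constant times
$$\frac e{\sigma^2D(\sigma)}\int_{|r|\le\sigma}r^2\pi D\lesssim e\,\sigma\pi(\sigma)\lesssim e.$$

Suppose $|r|>\sigma/2$. Then (2.7) applies with $b=3|r|$ to both $S=T$ and $S=T-r$. This gives $\pi D(r)I(r)\lesssim e$, and we conclude since $\int p(T-r)\,dr=1$. ∎

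We can now compare a bridge with endpoint $S+r$ to a bridge with endpoint $S$ to which a jump of size $r$ has been added. Their difference is controlled by the cost of merging two jumps.

**Proposition 2.5.** *Let $F$ be a bounded measurable function of $\omega$. Suppose that, for a.e. $(\omega,x,y,r,s)$ with $x,y\in(0,1]$,*
$$|F(\omega+\delta_{y,s}+\delta_{x,r})-F(\omega+\delta_{y,s+r})|\le B(\omega+\delta_{y,s},r).$$
*Then*
$$\iint\pi D(r)\,p(S)\,\Big|\nu_{S+r}(F)-\int_0^1\nu_S\big(F(\cdot+\delta_{x,r})\big)dx\Big|^2dS\,dr\ \lesssim\ \int\pi D(r)\,\mathbb E\,B(\omega,r)^2\,dr.$$

*Proof.* Change variables to $T=S+r$ and set $\Phi(\omega)=\Phi_{T,y}(\omega)=F(\omega+\delta_{y,T-R(\omega)})$. Then $\Phi(\omega+\delta_{x,r})=F(\omega+\delta_{y,S-R(\omega)}+\delta_{x,r})$. The difference to be estimated is therefore the average over $x,y$ of
$$\mathbb E[\Phi(\bar\rho_T-\bar\rho_{T-r})]-\mathbb E[\bar\rho_{T-r}\,\mathfrak d_{x,r}\Phi].$$
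Apply Lemma 2.4 to the first term and Jensen's inequality to the second. The left-hand side of the claim is then $\lesssim\iint e(T,y)\,dT\,dy$, where $e(T,y)$ is the quantity $e$ of Lemma 2.4 for $\Phi_{T,y}$.

By assumption, $|\mathfrak d_{x,r}\Phi|\le B(\omega+\delta_{y,T-r-R},r)$ almost everywhere. By (2.3), for each $r$,
$$\iint\mathbb E\big[\rho_{T-r}B(\omega+\delta_{y,T-r-R},r)^2\big]\,dT\,dy=\mathbb E\,B(\omega,r)^2 ,$$
which completes the proof. ∎

## 3 The Dirichlet form of the Lévy Castle

### 3.1 The largest and the smallest domain

**Definition 3.1.** Let $\mathcal W$ be the set of $F\in L^2(\mu)$ for which there is $\nabla F\in L^2(\mu\otimes dx\otimes\pi D(r)dr)$ such that, for a.e. $(h,x,y,r,s)$,
$$F(h+s\chi_y+r\chi_x)-F(h+(s+r)\chi_y)=\int_y^x\nabla F(h+s\chi_y;v,r)\,dv.\tag{3.1}$$
For an interval $I$, set
$$\mathcal E_I(F)=\frac12\,\mathbb E\int_I\int\pi D(r)\,|\nabla F(h;x,r)|^2\,dr\,dx,\qquad\mathcal E=\mathcal E_{\mathbb R}.$$

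Condition (3.1) says two things. First, $x\mapsto F(h+r\chi_x)$ has an absolutely continuous version with derivative $\nabla F(h;\cdot,r)$. In particular, $\nabla F$ is determined by $F$. Second, when the added wall reaches another wall, this version takes the value of $F$ at the merged configuration. By (2.2), $\mathcal E$ is the form described in the introduction.

We next introduce a class of explicit observables. For $\ell>0$, $J\ge0$ and $\theta\in(0,\ell)$, let $H^\theta=(h(\theta+j\ell))_{|j|\le J}$. This vector lives in $\mathbb R^{2J+1}$ modulo constants in $M\mathbb Z$, and its law does not depend on $\theta$. For a function $g$ on that space, set
$$\nabla_{j,r}g(H)=g(H+r\mathbf 1_{\ge j})-g(H+r\mathbf 1_{>j}),\qquad e_j(g)=\frac12\int\pi D(r)\,\mathbb E|\nabla_{j,r}g(H^\theta)|^2\,dr.$$
Let $\mathcal C$ be the linear span of all functions
$$F(h)=\frac1\ell\int_0^\ell g_\theta(H^\theta)\,d\theta,\tag{3.2}$$
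where $\ell$ and $J$ are arbitrary and $(\theta,H)\mapsto g_\theta(H)$ is smooth with compact support.

For $F$ as in (3.2) and *every* $h$, the map $x\mapsto F(h+r\chi_x)$ is Lipschitz. Its derivative at $x=\theta+j\ell$ is $-\ell^{-1}\nabla_{j,r}g_\theta(H^\theta)$ if $|j|\le J$, and zero otherwise. Hence $\mathcal C\subset\mathcal W$, $|\nabla F|\lesssim|r|\wedge1$, and
$$\mathcal E(F)=\frac1{\ell^2}\int_0^\ell\sum_{|j|\le J}e_j(g_\theta)\,d\theta.\tag{3.3}$$

Bounded continuous functions of finitely many heights are dense in $L^2(\mu)$, and $h$ is continuous in probability. It follows that, for $F\in L^2(\mu)$,
$$\sup_\theta\|\mathbb E[F\mid H^\theta]-F\|_2\to0\qquad\text{as }\ell\to0,\ J\ell\to\infty.\tag{3.4}$$
In particular, $\mathcal C$ is dense in $L^2(\mu)$.

**Lemma 3.2.** *$(\mathcal E,\mathcal W)$ is a Dirichlet form on $L^2(\mu)$. Bounded functions are dense in $\mathcal W$ for the norm $(\|F\|_2^2+\mathcal E(F))^{1/2}$.*

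*Proof.* Let $F_k$ be Cauchy for this norm. Along a subsequence, for $\mu$-a.e. $h$, $F_k(h)$ converges and $\nabla F_k(h;\cdot,\cdot)$ converges in $L^2(dx\,\pi D\,dr)$. Adding jumps preserves null sets, so (3.1) passes to the limit. Thus the form is closed.

If $\varphi$ is smooth with bounded derivative, the chain rule in (3.1) gives $\varphi(F)\in\mathcal W$, with $\nabla\varphi(F)(h;x,r)=\varphi'(F(h+r\chi_x))\nabla F(h;x,r)$. This yields both the Markov property and the density of bounded functions. ∎

We write $P_t$ for the associated semigroup.

**Remark 3.3.** The walls do interact. Consider $F=\sum_i\varphi(x_i)\psi(r_i)$ with non-zero $\varphi\in C_c^\infty(\mathbb R)$ and $\psi\in C_c^\infty(\mathbb R^*)$. This observable has finite energy for independent walls. It is not in $\mathcal W$, because (3.1) would force $\psi(s)+\psi(r)=\psi(s+r)$.

### 3.2 Coarse-graining and uniqueness

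**Theorem 3.4.** *$\mathcal C$ is dense in $\mathcal W$.*

The key point is that conditioning on a grid of heights increases the energy by at most a constant factor, however fine the grid is.

**Proposition 3.5.** *Let $F\in\mathcal W$ be bounded, $y_j=\theta+j\ell$, and $g(H^\theta)=\mathbb E[F\mid H^\theta]$. Then, for $|j|<J$,*
$$e_j(g)\lesssim\ell\,\mathcal E_{(y_{j-1},y_{j+1}]}(F).$$

*Proof.* By (R3) we can choose $b$ with $\ell b\pi(b)=1$. Measure lengths in units of $\ell$ and heights in units of $b$. This replaces $(\pi,D)$ by $(\pi(b\,\cdot)/\pi(b),D(b\,\cdot))$, which is regular with the same constants. It multiplies $e_j$ by $\ell$ and $\mathcal E$ by $\ell^2$. We may therefore assume $\ell=1$ and $\pi(1)=1$.

Given $H=H^\theta$, the jumps in the different blocks $(y_{i-1},y_i]$ form independent bridges. Let $I=(y_{j-1},y_j]$ and $I'=(y_j,y_{j+1}]$, and define
$$m_I(H,r)=\int_I\mathbb E[F(h+r\chi_x)\mid H]\,dx,$$
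and $m_{I'}$ likewise. Decompose
$$\nabla_{j,r}g=\big(g(H+r\mathbf 1_{\ge j})-m_I\big)+\big(m_I-m_{I'}\big)+\big(m_{I'}-g(H+r\mathbf 1_{>j})\big).$$

The square of the middle term is at most $2\,\mathbb E[\int_{I\cup I'}|\nabla F(h;v,r)|^2dv\mid H]$. Its contribution to $e_j(g)$ is thus $\lesssim\mathcal E_{I\cup I'}(F)$.

For the first term, note that adding $r\mathbf 1_{\ge j}$ to $H$ increases the increment over $I$ by $r$ and changes no other increment. Freeze the profile to the left of $I$ and the increments to the right of $I$, and view $F$ as a function of the jumps in $I$. By (3.1), the hypothesis of Proposition 2.5 holds with $B=\|\nabla F(\,\cdot\,;\cdot,r)\|_{L^2(I)}$. The first term is an average, over the frozen variables, of the difference estimated in that proposition. By Jensen's inequality it contributes $\lesssim\mathcal E_I(F)$.

The third term is treated in the same way, with $I'$ in place of $I$. ∎

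*Proof of Theorem 3.4.* Let $F\in\mathcal W$ be bounded. It suffices to find $F_k\in\mathcal C$ with $F_k\to F$ in $L^2(\mu)$ and $\sup_k\mathcal E(F_k)<\infty$. Indeed, such a sequence converges weakly to $F$ in the Hilbert space $\mathcal W$, and the closure of $\mathcal C$ is weakly closed.

*Step 1: the boundary terms.* Fix $\ell$ and $\theta$. Write $g^J=g^J_\theta$ for the function of Proposition 3.5, and $\mathcal F_J=\sigma(H^\theta)$. For $J\ge1$, the independence of the increments gives
$$\nabla_{J,r}g^J=\mathbb E[\nabla_{J,r}g^{J+1}\mid\mathcal F_J]+\mathbb E[\nabla_{J+1,r}g^{J+1}\mid\mathcal F_J].\tag{3.5}$$
The first term has energy at most $e_J(g^{J+1})$, to which Proposition 3.5 applies.

For the second term, let $S=H_{J+1}-H_J$ have density $p_\ell$, and set $\zeta_r=p_\ell(S-r)/p_\ell(S)-1$. This variable is centred and independent of $\mathcal F_J$. By Lemma 2.3 it is bounded for each $r$, and $\mathbb E|\zeta_r|\le C_\ell(|r|\wedge1)$. The second term of (3.5) equals
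$$\mathbb E[g^{J+1}\zeta_r\mid\mathcal F_J]=\mathbb E[(g^{J+1}-g^J)\zeta_r\mid\mathcal F_J].$$
It is bounded by $C_\ell\|F\|_\infty(|r|\wedge1)$. For each $r$ and $\theta$, it tends to $0$ in $L^2$ as $J\to\infty$, by martingale convergence.

The index $-J$ is treated in the same way, using that the law of $H$ is invariant under the addition of constants. By Proposition 3.5 and dominated convergence,
$$\limsup_{J\to\infty}\ \frac1{\ell^2}\int_0^\ell\sum_{|j|\le J}e_j(g_\theta^J)\,d\theta\le C\,\mathcal E(F),\tag{3.6}$$
with $C$ independent of $\ell$.

*Step 2: smoothing.* Fix $\ell$ and $J$. Multiply $g^J_\theta$ by $\varphi_L(H)=\prod_i\varphi((H_i-H_{i-1})/L)$, where $\varphi$ is a smooth $[0,1]$-valued cut-off equal to $1$ near $0$. Since $|\nabla_{j,r}\varphi_L|\lesssim|r/L|\wedge1$, we have $e_j(\varphi_L)\to0$ as $L\to\infty$. Moreover,
$$e_j(g^J_\theta\varphi_L)\le2e_j(g^J_\theta)+2\|F\|_\infty^2e_j(\varphi_L).$$
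Next, cut off near $\theta\in\{0,\ell\}$ and mollify in $(\theta,H)$. Translations commute with $\nabla_{j,r}$. Since $|p_\ell'|\le C_\ell\,p_\ell$, sufficiently small translations change the density of $H$ by a factor at most $2$. By convexity, mollification at a small enough scale at most doubles the right-hand side of (3.3).

Hence $\ell^{-1}\int_0^\ell g^J_\theta(H^\theta)d\theta$ is an $L^2$-limit of elements of $\mathcal C$. By (3.6), for $J$ large these have energy at most $4C\mathcal E(F)+1$. We conclude with (3.4). ∎

**Corollary 3.6.** *For every $F\in L^2(\mu)$, $P_tF\to\mathbb EF$ in $L^2(\mu)$ as $t\to\infty$.*

*Proof.* By the spectral theorem and truncation, it suffices to show that a bounded $F\in\mathcal W$ with $\mathcal E(F)=0$ is constant.

By Proposition 3.5, $g^J$ depends only on $(H_{-J},H_J)$. Fix $J_0$. Given $\mathcal F_{J_0}$, this pair is obtained from $(H_{-J_0},H_{J_0})$ by running two independent random walks with absolutely continuous steps for $J-J_0$ steps. Such walks forget their starting points in total variation. Letting $J\to\infty$ shows that $g^{J_0}=\mathbb E[g^J\mid\mathcal F_{J_0}]$ is constant. By (3.4), so is $F$. ∎

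## 4 The discrete interfaces and convergence

### 4.1 The discrete forms

Below, $n$ runs through a sequence of positive reals tending to infinity, and $[x]=\lfloor nx\rfloor/n$.

**Definition 4.1.** A *lattice approximation* of a regular pair $(\pi,D)$ is a sequence of $(f_n,c_n)$-models, placed on the lattice $n^{-1}\mathbb Z$ and sped up by $n^2$, with the following properties. Write $\pi_n=nf_n$.

1. $(\pi_n,c_n)\to(\pi,D)$ locally uniformly on $\mathbb R^*$.
2. For some $\varepsilon_n\to0$, the pairs $(\pi_n,c_n)$ satisfy (R1)–(R4) for $0\le r\le s$, with $\lambda=(s\vee\varepsilon_n)/(r\vee\varepsilon_n)$ and constants independent of $n$.

Every regular pair has such an approximation. For $\varepsilon\to0$, take
$$n=\int\pi(|r|\vee\varepsilon)\,dr,\qquad\pi_n=\pi(|\cdot|\vee\varepsilon),\qquad c_n=D(|\cdot|\vee\varepsilon).\tag{4.1}$$

Fix a lattice approximation. Comparing with the values at $r=1$, we find
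$$\pi_n(r)+\pi_nc_n(r)\lesssim\begin{cases}(|r|\vee\varepsilon_n)^{-3+\delta},&|r|\le1,\\|r|^{-1-\delta},&|r|\ge1,\end{cases}\qquad\pi_n(r)\gtrsim\langle r\rangle^{-3},\qquad c_n(r)\gtrsim\langle r\rangle^{-2}.\tag{4.2}$$

We extend profiles to $\mathbb R$ by $h(x)=h([x])$ and write $\eta_x=h(x)-h(x-1/n)$. Let $\mu_n$ be the law on $\mathcal X$ under which the $\eta_x$ are i.i.d. with density $f_n$ and $h(0)$ is independent and uniform modulo $M$.

By (4.2) and the invariance principle for triangular arrays [JS, Chapter VII], $\mu_n\to\mu$ in the local Skorokhod topology. We realise $h^n\sim\mu_n$ and $h\sim\mu$ on one probability space, with $h^n\to h$ almost surely. In particular, the macroscopic jumps converge in position and size.

Let $F_n\in L^2(\mu_n)$ and $F\in L^2(\mu)$. We say that $F_n\to F$ *strongly* if $F_n(h^n)\to F(h)$ in $L^2$. We say that $F_n\to F$ *weakly* if $\sup_n\|F_n\|_2<\infty$ and $\mathbb E[F_n(h^n)G(h)]\to\mathbb E[F(h)G(h)]$ for all $G\in L^2(\mu)$. The same definitions apply to Hilbert space valued functions.

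Bounded sequences have weakly convergent subsequences, and norms are weakly lower semicontinuous. Weak convergence together with convergence of the norms implies strong convergence.

The dynamic is reversible for $\mu_n$. It has bounded rates and finite range, so bounded local functions are a core for its Dirichlet form $\mathcal E_n$. To compute $\mathcal E_n$, parametrise an update of two neighbouring increments as $(w+r,w')\to(w,w'+r)$. Define
$$\nabla_nF(h;v,r)=n\big(F(h+r\chi_{[v]+1/n})-F(h+r\chi_{[v]})\big),$$
$$k_n(w,w',r)=n\,c_n(w+w'+r)\,\frac{f_n(w+r)f_n(w'+r)}{f_n^{*2}(w+w'+r)}.$$
In equilibrium, such updates occur at each site with intensity $n\,k_n(w,w',r)f_n(w)f_n(w')\,dw\,dw'dr$. Therefore, with $w=\eta_{[v]}$ and $w'=\eta_{[v]+1/n}$,
$$\mathcal E_n(F)=\frac12\,\mathbb E\iint k_n\,|\nabla_nF|^2\,dr\,dv=\mathbb E\iint k_n\,\mathbf 1_{|w|<|w+r|}\,|\nabla_nF|^2\,dr\,dv.\tag{4.3}$$
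The second equality holds because reversing an update, which is the map $(w,w',r)\mapsto(w+r,w'+r,-r)$, exchanges the event $\{|w|<|w+r|\}$ with its complement.

**Lemma 4.2.** *We have $f_n^{*2}\lesssim f_n$, and $nf_n^{*2}\to2\pi$ locally uniformly on $\mathbb R^*$. Moreover, for $w,w'$ independent with density $f_n$,*
$$\mathbb E\int\big|k_n\mathbf 1_{|w|<|w+r|}-\tfrac12\pi D(r)\big|\,(r^2\wedge1)\,dr\to0 .$$

The next lemma says that weak convergence survives the insertion of walls.

**Lemma 4.3.** *Let $k\in\{1,2\}$, and let $U_n\to U$ weakly, with values in a separable Hilbert space $\mathcal H$. Let $G$ be a bounded continuous function of finitely many heights. Let $\psi:(\mathbb R^2)^k\to\mathcal H$ be continuous with compact support, vanishing near $\{x_1=x_2\}$ if $k=2$. Then*
$$\mathbb E\int\Big\langle U_n\Big(h^n+\sum_is_i\chi_{[x_i]}\Big),\psi(x,s)\Big\rangle G(h^n)\,dx\,ds\ \to\ \mathbb E\int\Big\langle U\Big(h+\sum_is_i\chi_{x_i}\Big),\psi(x,s)\Big\rangle G(h)\,dx\,ds.$$
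*Moreover, if $(x,s)$ is uniform on a rectangle in $\mathbb R^2$, then the density of $h^n+s\chi_{[x]}$ with respect to $\mu_n$ is bounded in $L^4(\mu_n)$.*

### 4.2 Convergence of the forms

**Proposition 4.4.** *For $F\in\mathcal C$, $F(h^n)\to F(h)$ in $L^2$ and $\mathcal E_n(F)\to\mathcal E(F)$.*

*Proof.* Almost surely, $h^n\to h$ Lebesgue-a.e. This gives the first claim, and also shows that $\nabla F(h^n;\cdot,r)\to\nabla F(h;\cdot,r)$ in $L^1(\mathbb R)$.

Now $\nabla_nF(h^n;v,r)$ is the average of $\nabla F(h^n;\cdot,r)$ over the lattice cell containing $v$. It therefore converges in measure to $\nabla F(h;v,r)$. It is bounded by $C(|r|\wedge1)$ and vanishes for $v$ outside a fixed compact set. The second claim follows from (4.3) and Lemma 4.2. ∎

**Proposition 4.5.** *Suppose that $F_n\to F$ weakly, $\sup_n\|F_n\|_\infty<\infty$ and $\liminf_n\mathcal E_n(F_n)<\infty$. Then $F\in\mathcal W$ and $\mathcal E(F)\le\liminf_n\mathcal E_n(F_n)$.*

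*Proof.* We may assume that $\mathcal E_n(F_n)$ converges. Let $\varrho=1/\log n$, and write $\nabla_nF_n=V_n+V_n'$, where
$$V_n=\mathbf 1_{|w|\vee|w'|\le\varrho}\,\nabla_nF_n .$$

*Step 1: the main part.* By Lemma 4.2, $k_n\mathbf 1_{|w|<|w+r|}\to\frac12\pi D(r)$ uniformly over $|w|,|w'|\le\varrho$ and $r$ in any compact set $\Gamma\subset\mathbb R^*$. By (4.3), $V_n$ is therefore bounded in $L^2(\mu_n;L^2(\mathbb R\times\Gamma))$. Along a subsequence it converges weakly, for every $\Gamma$, to a limit $V$, and
$$\frac12\,\mathbb E\iint\pi D(r)\,V^2\,dr\,dv\le\lim_n\mathcal E_n(F_n).$$
It remains to show that (3.1) holds with $\nabla F=V$.

*Step 2: collisions.* The remainder $V'_n$ accounts for the steps at which the moving wall meets another one. We claim that, for every bounded interval $I$,
$$\mathbb E\int_I\int_\Gamma|V_n'|\,dr\,dv\to0.\tag{4.4}$$
Call $(w,w',r)$ *good* if
$$|w|\wedge|w'|\le\varrho,\qquad|w|\vee|w'|\le1/\varrho,\qquad|w+r|\wedge|w'+r|\ge2\varrho.$$
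By (4.2), $\mathbb P(|w|>\varrho)\lesssim\varrho^{-2}/n$. For $r\in\Gamma$, the three conditions fail with probabilities $\lesssim\varrho^{-4}/n^2$, $\varrho^\delta/n$ and $\varrho/n$ respectively. These are all $o(1/n)$, while $|\nabla_nF_n|\lesssim n$. Triples which are not good thus contribute $o(1)$ to (4.4).

Consider a good triple with, say, $|w|\le\varrho$, and let $T=w+w'+r$. Then $|w'+r|/2\le|T|\lesssim1/\varrho$. Hence $f_n^{*2}(T)\lesssim f_n(T)\lesssim f_n(w'+r)$. Also $c_n(T)\gtrsim\varrho^2$ and $\pi_n(w+r)\gtrsim1$. It follows that $k_n\gtrsim\varrho^2$.

Since $V'_n\neq0$ only with probability $\lesssim\varrho^{-2}/n$, the Cauchy–Schwarz inequality bounds the contribution of the good triples by $C(\varrho^{-4}\mathcal E_n(F_n)/n)^{1/2}$. This proves (4.4).

*Step 3: the boundary condition.* Telescoping gives the exact identity
$$F_n(h^n+s\chi_{[y]}+r\chi_{[x]})-F_n(h^n+(s+r)\chi_{[y]})=\int_{[y]}^{[x]}(V_n+V_n')(h^n+s\chi_{[y]};v,r)\,dv.\tag{4.5}$$
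Let $G$ be as in Lemma 4.3, and let $\psi(x,y,r,s)$ be continuous with compact support in $\{x\ne y,\ r\ne0\}$. Multiply (4.5) by $G(h^n)\psi$, integrate, and take expectations.

The two terms on the left converge by Lemma 4.3, with $k=2$ and $k=1$ respectively.

The term containing $V_n$ converges by the same lemma, with $k=1$, $\mathcal H=L^2(\mathbb R\times\Gamma)$ and the test function
$$(y,s)\mapsto\Big((v,r)\mapsto\int\psi(x,y,r,s)(\chi_y-\chi_x)(v)\,dx\Big).$$
Replacing $\chi_y-\chi_x$ by $\chi_{[y]}-\chi_{[x]}$ changes this test function by $O(n^{-1/2})$ in $\mathcal H$, which is negligible by the density bound in Lemma 4.3.

For the term containing $V_n'$, integrate first over $(x,r)$ only, and view all terms as functions of $(h^n,y,s)$. The left-hand side is bounded. The term containing $V_n$ is bounded in $L^{3/2}$, by Hölder's inequality and the density bound. So, by (4.5), the term containing $V_n'$ is uniformly integrable. It tends to $0$ in measure, by (4.4) and the density bound. Hence its integral tends to $0$.

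Since $G$ and $\psi$ were arbitrary, (3.1) holds with $\nabla F=V$. ∎

### 4.3 Tightness and convergence

Let $h^n(t,x)$ denote the real-valued lattice process, started from i.i.d. increments with density $f_n$ and $h^n(0,0)=0$.

**Theorem 4.6.** *For every regular pair $(\pi,D)$ there is a reversible Markov interface $\mathfrak h^{\pi,D}$ such that $h^n\to\mathfrak h^{\pi,D}$ for every lattice approximation of $(\pi,D)$. For each $M$, its invariant law is $\mu$ and its semigroup is $P_t$.*

We call $\mathfrak h^{\pi,D}$ the *Lévy Castle* with characteristics $(\pi,D)$.

*Proof. Step 1: semigroups.* Fix $M$. Let $\phi_n\to\phi$ strongly, with $\sup_n\|\phi_n\|_\infty<\infty$. Let $F_n=(1-L_n)^{-1}\phi_n$, where $L_n$ is the generator of the lattice model. Then $\|F_n\|_\infty\le\|\phi_n\|_\infty$, $\mathcal E_n(F_n)\le\|\phi_n\|_2^2$, and $F_n$ minimises
$$\mathcal J_n(F)=\|F\|_2^2+\mathcal E_n(F)-2\langle\phi_n,F\rangle.$$
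Define $\mathcal J$ on $\mathcal W$ in the same way, and let $F$ be a weak subsequential limit of $F_n$. By Proposition 4.5, Proposition 4.4 and Theorem 3.4, in this order,
$$\mathcal J(F)\le\liminf_n\mathcal J_n(F_n)\le\limsup_n\mathcal J_n(F_n)\le\inf_{\mathcal C}\mathcal J=\min_{\mathcal W}\mathcal J.$$
Hence $F=(1-L)^{-1}\phi$, where $L$ generates $P_t$, and equality holds throughout. This forces $\|F_n\|_2\to\|F\|_2$, so $F_n\to F$ strongly.

By iteration, all polynomials of the resolvents converge strongly. For $t>0$, $e^{-ts}$ is a continuous function of $(1+s)^{-1}\in[0,1]$. By the Weierstrass and spectral theorems, $e^{tL_n}\phi_n\to P_t\phi$ strongly.

Now let $\phi_0,\dots,\phi_m$ be bounded continuous functions on $\mathcal X$, each depending on finitely many heights, and let $0=t_0<\dots<t_m$. With $U$ uniform on $[0,M)$ and independent, we obtain
$$\mathbb E\prod_i\phi_i(h^n(t_i,\cdot)+U)\to\int\phi_0\,P_{t_1}\big(\phi_1P_{t_2-t_1}(\phi_2\cdots)\big)\,d\mu.\tag{4.6}$$

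*Step 2: tightness.* The spatial increments are tight by stationarity, so we only need to consider $h^n(t,0)$. Let $k\ne0$ and $M=2\pi/|k|$. Let $F_k(h)=\int\varphi(\theta)e^{ikh(\theta)}d\theta$, where $\varphi$ is a smooth probability density with compact support in $(0,1)$. The real and imaginary parts of $F_k$ lie in $\mathcal C$. By reversibility and Proposition 4.4,
$$\limsup_n\mathbb E|F_k(h^n(t,\cdot))-F_k(h^n(0,\cdot))|^2\le2t\,\mathcal E(F_k)\lesssim t\int(k^2r^2\wedge1)\,\pi D(r)\,dr.$$
The right-hand side tends to $0$ as $k\to0$. So does $\lim_n\mathbb E|F_k(h^n)-e^{ikh^n(0)}|^2$. Therefore
$$\lim_{k\to0}\limsup_n\mathbb E|e^{ikh^n(t,0)}-1|^2=0,$$
which implies that $h^n(t,0)$ is tight.

*Step 3: conclusion.* By (4.6), the characteristic function of $(h^n(t_i,x_i)-h^n(0,0))_{i\le m}$ converges at every point of $(2\pi/M)\mathbb Z^m$, for every $M$. The limit depends only on $(\pi,D)$. These points are dense, so tightness gives convergence of the finite-dimensional distributions.

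By (4.6), the limit modulo $M$ is the stationary Markov process with semigroup $P_t$ and invariant law $\mu$. It is reversible since $P_t$ is self-adjoint, and mixing by Corollary 3.6. It is translation invariant since $\mu$ and $\mathcal E$ are. ∎

### 4.4 The renormalisation flow

Rescaling acts on Lévy Castles by dilating their characteristics.

**Proposition 4.7.** *Let $(\pi,D)$ be regular and $b>0$. Set $\ell=1/(b\pi(b))$, $\pi_b=\pi(b\,\cdot)/\pi(b)$ and $D_b=D(b\,\cdot)/D(b)$. Then*
$$b^{-1}\,\mathfrak h^{\pi,D}\big(\ell^2t/D(b),\,\ell x\big)\ \overset{\rm law}{=}\ \mathfrak h^{\pi_b,D_b}(t,x).$$
*Moreover, if regular pairs $(\pi^k,D^k)$ with common constants converge locally uniformly on $\mathbb R^*$ to $(\pi,D)$, then $\mathfrak h^{\pi^k,D^k}\to\mathfrak h^{\pi,D}$.*

*Proof.* Apply the rescaling to a lattice approximation of $(\pi,D)$. It replaces $(n,f_n,c_n)$ by $(n\ell,\ bf_n(b\,\cdot),\ c_n(b\,\cdot)/D(b))$, which is a lattice approximation of $(\pi_b,D_b)$. The first claim follows from Theorem 4.6.

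For the second, fix finitely many space-time points. For each $k$, apply (4.1) to $(\pi^k,D^k)$. Choose $\varepsilon\le1/k$ so small that $n\ge k$ and that the law of the lattice model at these points is within Prokhorov distance $1/k$ of that of $\mathfrak h^{\pi^k,D^k}$. The resulting sequence is a lattice approximation of $(\pi,D)$, so Theorem 4.6 applies. ∎

For $\pi=|r|^{-1-a}$ and $D=|r|^{-\gamma}$ we have $(\pi_b,D_b)=(\pi,D)$, $b=\ell^\alpha$ and $\ell^2/D(b)=\ell^z$. This is the scale invariance in Theorem 1.1.

*Proof of Theorem 1.2.* For a point $(\alpha_i,z_i)\in\mathcal T$, write $a_i=1/\alpha_i$ and $\gamma_i=(z_i-2)/\alpha_i$.

1. Let $(\pi,D)$ equal $(|r|^{-1-a_0},|r|^{-\gamma_0})$ for $|r|\le1$ and $(|r|^{-1-a_1},|r|^{-\gamma_1})$ for $|r|\ge1$. This pair is regular. The pairs $(\pi_b,D_b)$ converge to the first power law as $b\to0$ and to the second as $b\to\infty$. Apply Proposition 4.7.

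2. Let $\pi(r)=|r|^{-1-a}u(a\log_2|r|)$ and $D(r)=|r|^{-\gamma}$, where $u$ is smooth, positive, non-constant and $1$-periodic, with $u(0)=1$. This pair is regular, and Proposition 4.7 with $b=2^\alpha$ gives invariance for $\lambda=2$. Invariance for all $\lambda$ fails, since the spatial increments are not stable.

3. Choose $(\alpha_k,z_k)_{k\ge0}$ in $\mathcal K$ having every point of $\mathcal K$ as a subsequential limit. Let $\pi$ and $D$ be continuous and even, and proportional to $|r|^{-1-a_k}$ and $|r|^{-\gamma_k}$ on $e^{k^2}\le|r|\le e^{(k+1)^2}$. For $|r|\le1$, use the exponents with $k=0$. Since $\mathcal K$ is compact, $(\pi,D)$ is regular.

   Take $f$ proportional to $\pi(|\cdot|\vee1)$ and $c=D(|\cdot|\vee1)$. Up to fixed units of length and time, this is the model (4.1) with $\varepsilon=1$. Rescale it as in Proposition 4.7, with $b=e^{k^2+k}$. Along any subsequence on which $(\alpha_k,z_k)\to(\alpha,z)$, we obtain a lattice approximation of the power law with exponents $(\alpha,z)$. By Theorem 4.6 it converges to $\mathfrak h_{\alpha,z}$.

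The last assertion of the theorem follows from (4.1) and Theorem 4.6. ∎

## Appendix A Some proofs

*Proof of Lemma 2.2.* Give the points independent uniform marks in $[0,1]$, and let $\mathcal G_t$ be generated by the points with marks at most $t$. By the Clark–Ocone formula for square-integrable Poisson functionals [LP], the martingale $N_t=\mathbb E[\Phi\mid\mathcal G_t]-\mathbb E\Phi$ is the compensated Poisson integral of $\mathbb E[\mathfrak d_v\Phi\mid\mathcal G_{t-}]$. Set $X=\|\mathfrak d\Phi\|_{L^2(\mathfrak m)}$. The predictable bracket of $N$ satisfies
$$\langle N\rangle_1=\int_0^1\big\|\mathbb E[\mathfrak d\Phi\mid\mathcal G_t]\big\|^2_{L^2(\mathfrak m)}dt\le\sup_t\mathbb E[X\mid\mathcal G_t]^2 .$$
For $q\le2$, Burkholder's inequality holds with the predictable bracket: $\|N_1\|_q\lesssim\|\langle N\rangle_1^{1/2}\|_q$. Take $q=3/2$ and apply Doob's maximal inequality. ∎

*Proof of Lemma 4.2.* By (4.2), $f_n\to\delta_0$ weakly. For $T\ge0$,
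$$f_n^{*2}(T)=2\int_{s<T/2}f_n(s)f_n(T-s)\,ds,$$
and $f_n(T-s)\lesssim f_n(T)$ on this range. This gives the first two claims. It also shows that, for $T\ne0$, the probability density $f_n(s)f_n(T-s)/f_n^{*2}(T)$ converges weakly to $\frac12(\delta_0+\delta_T)$.

Let $s,s'$ be independent samples from this density, with expectation $\mathbb E_T$. Then
$$\mathbb E\int k_n\,(r^2\wedge1)\,dr=\int nf_n^{*2}(T)\,c_n(T)\,\mathbb E_T[(s-s')^2\wedge1]\,dT.\tag{A.1}$$
The integrand converges pointwise to $\pi D(T)(T^2\wedge1)$. It is at most
$$4c_n(T)\int\pi_n(s)f_n(T-s)(s^2\wedge1)\,ds.$$

Let $\bar T=|T|\vee\varepsilon_n$. The region $|s|\le2\bar T$ contributes $\lesssim\pi_nc_n(T)(\bar T^2\wedge1)$. By (4.2), this is dominated by a multiple of the integrable function $|T|^{-1+\delta}\wedge|T|^{-1-\delta}$.

For $|s|>2\bar T$, (R2) gives
$$c_n(T)f_n(T-s)\lesssim c_n(T)f_n(s)\lesssim(\bar T/|s|)^\delta c_n(s)f_n(T).$$
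After integration in $T$, this region contributes at most a constant times
$$\int\pi_nc_n(s)(s^2\wedge1)\Big(\int f_n(T)\big((\bar T/|s|)^\delta\wedge1\big)dT\Big)ds,$$
which tends to $0$ by (4.2) and dominated convergence. Hence (A.1) converges to $\int\pi D(r)(r^2\wedge1)dr$.

Inserting $\mathbf 1_{|w|<|w+r|}$ halves (A.1), by the symmetry used in (4.3). For each $r\ne0$, $k_n\mathbf 1_{|w|<|w+r|}\to\frac12\pi D(r)$ in probability. Scheffé's lemma now gives the last claim. ∎

*Proof of Lemma 4.3.* Let $k=1$. For a lattice point $x$, let $\bar\psi(x,s)$ be the average of $\psi(\cdot,s)$ over the cell $[x,x+1/n)$. Change variables from the pair (old increment $\eta'$, inserted size $s$) to the pair (old increment $\eta'$, new increment $\eta_x=\eta'+s$). The left-hand side becomes $\mathbb E\langle U_n(h^n),Z_n\rangle$, where
$$Z_n=\sum_{x\in n^{-1}\mathbb Z}\frac1{\pi_n(\eta_x)}\int\bar\psi(x,\eta_x-\eta')\,G\big(h^n-(\eta_x-\eta')\chi_x\big)f_n(\eta')\,d\eta' .$$

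Suppose $\psi$ is supported in $[-L,L]^2$. Then $\|Z_n\|\lesssim\Sigma_n:=\sum_{|x|\le L+1}q_n(\eta_x)$, where
$$q_n(\eta)=\frac1{\pi_n(\eta)}\int_{|\eta-\eta'|\le L}f_n(\eta')\,d\eta'.$$
We have $q_n\lesssim1$. For $|\eta|\le2L$ this follows from (4.2), and for $|\eta|>2L$ the integral is $\lesssim f_n(\eta)$. Also $\mathbb Eq_n(\eta_x)=2L/n$. Thus $\Sigma_n$ is a sum of independent, bounded, non-negative variables with bounded total mean, so all its moments are bounded. This proves the claim on the density.

The terms of $Z_n$ with $|\eta_x|\le\varepsilon$ have total $L^1$-norm $\lesssim\varepsilon$. The other terms converge in probability, because the jumps of $h^n$ larger than $\varepsilon$ converge and $f_n\to\delta_0$. Hence $Z_n$ converges in probability, and therefore in $L^2$, to
$$Z=\sum_i\frac{\psi(x_i,r_i)}{\pi(r_i)}\,G(h-r_i\chi_{x_i}).$$
By weak convergence, $\mathbb E\langle U_n(h^n),Z_n\rangle\to\mathbb E\langle U(h),Z\rangle$. By (2.2), this is the claimed limit.

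For $k=2$ and $n$ large, $[x_1]\ne[x_2]$ on the support of $\psi$. Apply the same change of variables at both sites. Now $Z_n$ is a sum over pairs of distinct sites, bounded by $C\Sigma_n^2$. The pairs in which one increment is at most $\varepsilon$ again have total $L^1$-norm $\lesssim\varepsilon$. We conclude as before, using (2.2) twice. ∎
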